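# Quaternions of Prescribed Norm and Short Paths in Isogeny Graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a randomized algorithm which finds, in any ideal class of a maximal order in the quaternion algebra ramified at $p$ and $\infty$, an ideal of any prescribed norm $N\ge p^{\kappa}$ prime to $p$. It runs in expected polynomial time, with no heuristic assumption and no appeal to the Riemann Hypothesis. (For $p\equiv1 \bmod 8$ the time bound uses the recent zero-free half-plane for Dirichlet $L$-functions.) It follows that the supersingular $\ell$-isogeny path problem reduces to the endomorphism ring problem, with paths of length $O(\log p)$. We also solve the quaternionic path problem in every dimension, and find paths of logarithmic length in the Ramanujan graphs of Lubotzky, Phillips and Sarnak. The main tool is a uniform count of the values of a quadratic polynomial which are the product of a small norm and a prime.

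## Section 1.

### 1.A: Ideals of a given norm and isogeny paths.

For an odd prime $p$ let $H$ be the quaternion algebra over $\mathbb Q$ ramified at $p$ and $\infty$. A left ideal $I$ of a maximal order in $H$ carries the positive definite integral quaternary form
$$Q_I(x)=\operatorname{nrd}(x)/\operatorname{nrd}(I).$$
If $Q_I(x)=N$, then $I\bar x/\operatorname{nrd}(I)$ is an integral ideal of norm $N$ in the class of $I$. Under Deuring's correspondence $x$ is an isogeny of degree $N$ between two supersingular elliptic curves. We study the problem of finding $x$ from $I$ and $N$. When $N$ is a power of a prime $\ell$, this is the quaternion $\ell$-isogeny path problem of [K-L-P-T].

Put $q=1$ if $p\equiv3 \pmod 4$ and $q=2$ if $p\equiv5\pmod 8$. If $p\equiv1\pmod 8$, let $q$ be the least prime $q\equiv3\pmod 4$ with $(\frac pq)=-1$. We call a randomized algorithm *efficient* if its output is always correct and its expected running time is polynomial in $q$ and the length of the input.

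For $p\not\equiv1\pmod 8$ this is ordinary expected polynomial time. The same holds for the remaining primes by the theorem of [Op] that no Dirichlet $L$-function vanishes in $\operatorname{Re}s>7/8$. Indeed the explicit formula then gives
$$\sum_{n\le x}\Lambda(n)\Big(1-\big(\tfrac{-4}{n}\big)\Big)\Big(1-\big(\tfrac np\big)\Big)=x+O(x^{7/8}\log^2px),$$
so that $q\ll(\log p)^{17}$. This is the only use that we make of [Op].

Below, $\kappa$ is a large absolute constant.

**Theorem 1.1.** *There is an efficient algorithm which, given a left ideal $I$ of a maximal order in $H$ and any integer $N\ge p^\kappa$ prime to $p$, finds $x\in I$ with $Q_I(x)=N$.*

The factorization of $N$ is not needed, and $N$ may be prime.

We say that the endomorphism ring of a supersingular curve $E/\mathbb F_{p^2}$ is given if we have an explicit isomorphism of $\operatorname{End}(E)$ with a maximal order. By [H-W, Theorem 1], finding one is equivalent to the other standard forms of the endomorphism ring problem.

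**Corollary 1.2.** *Let $E,E'$ be supersingular curves over $\mathbb F_{p^2}$ whose endomorphism rings are given.*

*(i) For any $N\ge p^\kappa$ prime to $p$, an isogeny $E\to E'$ of degree $N$ can be computed efficiently.*

*(ii) For any prime $\ell\ne p$, a path from $E$ to $E'$ in the $\ell$-isogeny graph, of length at most $\kappa\log_\ell p+1$, can be computed efficiently, the time being polynomial also in $\ell$.*

The opposite reduction is known unconditionally [P-W, Theorem 8.5]. So the $\ell$-isogeny path problem and the endomorphism ring problem are equivalent.

The algorithm of Kohel, Lauter, Petit and Tignol [K-L-P-T] finds paths of length $O(\log p)$ under heuristic assumptions on the distribution of primes. Wesolowski [Wes] gave a rigorous version under the generalized Riemann Hypothesis (GRH) and deduced the above equivalence under GRH. His Theorem 6.3 produces norms $n_1n_2$ or $\ell n_1n_2$ subject to $\log n_i\ge(\log p)^c$. Thus the length that it guarantees is a power of $\log p$, although the result is sometimes quoted with $O(\log p)$. Herlédan Le Merdy and Wesolowski [H-W] removed GRH from the reductions among the other basic isogeny problems, and singled out this reduction as the one left open. Mamah [Ma] replaces GRH by a factoring oracle.

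**Remarks 1.3**

1) The range $N\ge p^\kappa$, and the freedom to take any $N$ in it, are to our knowledge new even under GRH. A proof of GRH for Dirichlet $L$-functions has recently been announced (see [Liu]). We do not use it.

2) The range is optimal apart from the value of $\kappa$, since there are about $p/12$ classes and at most $N^{1+o(1)}$ ideals of norm $N$. Our $\kappa$ is very large. We do not approach the exponent $3$ reached heuristically in [P-S].

### 1.B: Higher dimensions and Ramanujan Cayley graphs.

Let $\mathcal O_0\subset H$ be the maximal order fixed in Section 3, and let $E_0$ be a curve with this endomorphism ring. Principal polarizations of $E_0^g$ correspond to positive definite hermitian matrices $G\in GL_g(\mathcal O_0)$ [I-K-O]. Polarized isogenies of multiplier $\ell^e$ correspond to solutions of (1.1) below. For $g=2$ a heuristic algorithm for this equation was given in [C-D-K-L-P-T].

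**Theorem 1.4.** *Given $g\geq1$, a prime $\ell\neq p$ and positive definite hermitian $G_1,G_2\in GL_g(\mathcal O_0)$, one can efficiently find $\Phi\in M_g(\mathcal O_0)$ with*
$$\Phi^*G_2\Phi=\ell^eG_1,\qquad \ell^e\le(\ell p)^{\kappa g^3}.\tag{1.1}$$
*The time is polynomial also in $g$ and $\ell$.*

Next let $\ell,r\equiv1\pmod 4$ be distinct primes with $r>2\sqrt\ell$. Let $X^{\ell,r}$ be the $(\ell+1)$-regular Ramanujan Cayley graph of $PSL_2(\mathbb F_r)$ or $PGL_2(\mathbb F_r)$ constructed in [L-P-S]. Short paths in it are found heuristically in [P-L-Q] and [CP-P]. Sardari [Sa] finds them assuming polynomial time factoring and a conjecture on sums of two squares.

**Theorem 1.5.** *A path of length at most $\kappa\log_\ell r$ between any two given vertices of $X^{\ell,r}$ can be found in expected time polynomial in $\ell$ and $\log r$.*

As in the earlier work, these problems are reduced to an equation $Af(v)+Bf(u)=N$ with $f=x^2+qy^2$. The usual method chooses $v$ at random and waits until $(N-Af(v))/B$ is prime. This leads to a Hardy–Littlewood problem with large coefficients, which [Wes] treats under GRH using [A-B-L].

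We instead choose a small norm $m=f(w)$ first, force $m$ to divide $(N-Af(v))/B$, and wait until the cofactor is prime. The extra variable $m$ allows us to use Linnik's dispersion method [Lin], which we carry out with Kloosterman's form of the circle method [Kl]. All that is then needed about the primes is a lower bound for their number.

Throughout, $c,c_0,c_1,\dots$ are absolute constants, and $c$ may change from line to line. The letter $\varpi$ denotes a prime, and $e(x)=e^{2\pi ix}$.

## Section 2. Products of a Norm and a Prime

In this section $q$ is any positive integer. Let $R=\mathbb Z[\sqrt{-q}]$, identified with $\mathbb Z^2$. Put $f(v)=v\bar v$, $\langle v,z\rangle=\operatorname{Re}(v\bar z)$ and $\chi=(\frac{-q}{\cdot})$. We use the following fact.

**(P)** *For $X\ge(2q)^{c_0}$, at least $(2q)^{-c_0}X/\log X$ primes up to $X$ are values of $f$, and at least that many are $\equiv-1\pmod{4q}$.*

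This is the lower bound in Chebotarev's theorem of Weiss [Wei], made explicit in [T-Z], applied to the ring class field of $R$ and to the cyclotomic field of level $4q$.

**Theorem 2.1.** *Let $A,B,L,N$ be positive integers with $2qAB^2\mid L$ and $N\ge L^{c_1}$. Suppose that $u_1,v_1\in R$ are given with*
$$(f(u_1)f(v_1),L)=1,\qquad Af(v_1)+Bf(u_1)\equiv N\pmod{4AL}.$$
*Then one can efficiently find $u,v\in R$ with $v\equiv v_1\pmod{2L}$ and $Af(v)+Bf(u)=N$.*

### 2.1 The counting problem

Put
$$M=\lfloor N^\delta\rfloor,\quad P=M^{1/10},\quad X=\frac N{4BM},\quad Y=\lfloor\sqrt N\rfloor,\quad W=\frac{4AL}B .$$
Here $\delta>0$ is a small absolute constant. We take $c_1$ large in terms of $\delta$, so that $N$ is large and $L$ is less than as small a fixed power of $M$ as we need.

The integers $W$ and $L$ have the same prime factors. For $v\equiv v_1\pmod{2L}$, the number $F(v)=(N-Af(v))/B$ is an integer congruent to $f(u_1)$ modulo $W$.

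Call $m$ *admissible* if $M<m\le2M$ and $(m,LN)=1$. For such $m$ let $\alpha(m)$ be the number of $w\in R$ with $f(w)=m$, so that $\alpha(m)\le4\tau(m)$. For other $m$ put $\alpha(m)=0$. Let
$$V_m=\{v\in R:\ v\equiv v_1\ (2L),\ \ m\mid F(v)\}.$$
For $(d,2q)=1$, the form $f$ takes each unit value modulo $d$ exactly
$$\nu(d)=d\prod_{\varpi\mid d}(1-\chi(\varpi)/\varpi)$$
times. Hence $V_m$ consists of $\nu(m)$ cosets modulo $2mL$.

Let $\mathcal P$ be the set of primes in $(\sqrt N,X]$ which are values of $f$. By (P), $|\mathcal P|\gg X/(q^c\log N)$. Let $T(m)$ be the number of $v\in V_m$ with $F(v)/m\in\mathcal P$.

**Proposition 2.2.**
$$\sum_m\alpha(m)\frac{T(m)}{\nu(m)}\gg\frac{N}{AL^2M\,q^c\log^5N}.$$

To prove this, fix a unit class $b$ modulo $W$ and an integer $n_b\equiv f(u_1)b^{-1}\pmod W$. For admissible $m\equiv b\pmod W$ and $v\in V_m$, define $k(v)\in\mathbb Z$ by
$$F(v)/m=n_b+Wk(v).$$
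Fix a smooth $\omega:\mathbb R\to[0,1]$, supported in $[1/4,2]$ and equal to $1$ on $[1/2,1]$. Put $D=mL$ and $\psi_m(y)=\omega(1-Bm(n_b+Wy)/N)$. Define
$$S_m(\theta)=\frac{\sqrt q\,D}{\pi\,\nu(m)}\sum_{v\in V_m}\psi_m(k(v))\,e(\theta k(v)),\qquad S=\sum_{m\equiv b\,(W)}\alpha(m)S_m .$$
If $n=n_b+Wk\in\mathcal P$ then $\psi_m(k)=1$, and so
$$\int_0^1S(\theta)e(-k\theta)\,d\theta=\sum_{m\equiv b\,(W)}\alpha(m)\frac{\sqrt q\,mL}{\pi\,\nu(m)}\,\#\{v\in V_m:F(v)=mn\}.\tag{2.1}$$
The major arcs $\mathfrak M$ consist of the points $a/d+\beta$ modulo $1$ with $(a,d)=1$, $d\le P$ and $|\beta|\le Y^{-3/2}$. Their complement is $\mathfrak m$.

### 2.2 Poisson summation

On a coset $v=v'+2Dz$ in $V_m$, the function $k(v)$ is the integral polynomial
$$G(z)=k(v')-\langle v',z\rangle-Df(z)=k_m^*-\frac{f(v)}{4D},\qquad k_m^*=\frac{N-Bmn_b}{BmW}.$$
Since $\langle v',v'\rangle=f(v')$ is prime to $D$, the linear form $\langle v',z\rangle$ is nonzero modulo every prime dividing $D$. For $(a,d)=1$, Poisson summation gives
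$$\sum_z\psi_m(G(z))\,e\big((\tfrac ad+\beta)G(z)\big)=\sum_{\xi\in\mathbb Z^2}\mathcal G(a,d;\xi)\,\mathcal I(\beta,\xi/d),\tag{2.2}$$
where
$$\mathcal G(a,d;\xi)=\frac1{d^2}\sum_{z\bmod d}e\Big(\frac{aG(z)+\xi\cdot z}d\Big),$$
$$\mathcal I(\beta,\eta)=\int_{\mathbb R^2}\psi_m(G(z))\,e(\beta G(z)-\eta\cdot z)\,dz .$$
The sum $S_m$ is $\sqrt qD/\pi$ times the average of (2.2) over the cosets.

**Lemma 2.3.**

*(i) $|\mathcal G(a,d;\xi)|\le2\sqrt q\,D/d$.*

*(ii) If $(d,D)>1$ then $\mathcal G(a,d;0)=0$.*

*(iii) If $(d,D)=1$ then $\mathcal G(a,d;\xi)=\chi(d)d^{-1}e((ak_m^*+s\bar a+s')/d)$. Here $k_m^*$ is read modulo $d$, $\bar a$ is the inverse of $a$, and the integers $s,s'$ are independent of $a$ and vanish for $\xi=0$.*

*Proof.* Squaring and differencing bounds $d^2|\mathcal G|^2$ by the number of $z$ modulo $d$ with $2Dz_1\equiv2Dqz_2\equiv0$. This is at most $4qD^2$, which gives (i).

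If $\varpi\mid(d,D)$, then replacing $z$ by $z+(d/\varpi)y$ multiplies $\mathcal G(a,d;0)$ by $e(-a\langle v',y\rangle/\varpi)$. This gives (ii).

In (iii) $d$ is prime to $2qBmW$, and $G(z)\equiv k_m^*-Df(z+v'/2D)\pmod d$. Completing the square leaves two quadratic Gauss sums, whose product is $\chi(d)d$. $\square$

Put $K=N/(4AD)$, so that $N^{1-3\delta}\le K\le X$. Let $\hat\psi_m(\beta)=\int\psi_m(y)e(\beta y)\,dy$. Then for every $j$,
$$\hat\psi_m(\beta)\ll_jK(1+K|\beta|)^{-j}.\tag{2.3}$$

**Lemma 2.4.**

*(i) $\mathcal I(\beta,0)=\pi\hat\psi_m(\beta)/(\sqrt qD)$.*

*(ii) If $d\le Y$ and $|\beta|\le1/(dY)$, then $\sum_{\xi\ne0}|\mathcal I(\beta,\xi/d)|\ll\sqrt q\,dY$.*

*(iii) If $d\le P$ and $|\beta|\le Y^{-3/2}$, this sum is $O(N^{-10})$.*

*Proof.* Write $v=\sqrt{N/A}\,(x_1+ix_2)$. Then $G=k_m^*-K|x|^2$ and $\psi_m(G)=\omega(|x|^2)$. Also $dz=Z_1Z_2\,dx$, where $Z_1=\sqrt{N/A}/(2D)$ and $Z_2=Z_1/\sqrt q$. Polar coordinates give (i).

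In general $|\mathcal I(\beta,\xi/d)|=Z_1Z_2|\mathcal J|$, where
$$\mathcal J=\int\omega(|x|^2)e(-s|x|^2-y\cdot x)\,dx,\qquad s=K\beta,\quad y=(Z_1\xi_1,Z_2\xi_2)/d .$$
The Fourier transform of $e(-s|x|^2)$ has modulus $1/(2|s|)$, so $\mathcal J\ll1/|s|$. If $|y|\ge6|s|$, integration by parts gives $\mathcal J\ll_j(1+|y|)^{-j}$.

There are $O((sd/Z_2)^2)$ nonzero $\xi$ with $|y|<6|s|$. They contribute $O(\sqrt q\,|s|d^2)=O(\sqrt q\,dY)$. The other nonzero $\xi$ contribute
$$\ll Z_1Z_2\sum_{\xi\ne0}(1+Z_2|\xi|/d)^{-3}\ll\sqrt q\,d^2 .$$
This proves (ii). In (iii) we have $|s|\le Y^{1/2}$ and $|y|\ge Y^{3/4}|\xi|$, so the bound from integration by parts applies to every term. $\square$

### 2.3 The minor arcs

**Lemma 2.5.** $\displaystyle\int_{\mathfrak m}|S|^2\ll_\varepsilon N^\varepsilon L^cM^2XP^{-1/2}$.

*Proof.* We expand the square as a sum over $m,m'$. Each $S_m$ has $O(X)$ nonzero Fourier coefficients, all of size $O(N^\varepsilon\sqrt qL)$. So the terms $m=m'$ contribute $O(N^\varepsilon L^cMX)$. It suffices to show that for $m\ne m'$,
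$$\int_{\mathfrak m}S_m\overline{S_{m'}}\ll N^\varepsilon XP^{-1/2}.\tag{2.4}$$
Fix a coset in $V_m$ and one in $V_{m'}$, and mark the objects belonging to the second with a dash. Put $\Delta=N(m'-m)\neq0$. Then $k_m^*-k_{m'}^*=\Delta/(BWmm')$.

Use the Farey dissection of order $Y$. The arc at $a/d$ is $-1/(dd_-)\le\beta<1/(dd_+)$, where $d_\pm\in(Y,Y+d]$ and $ad_\pm\equiv\mp1\pmod d$. Thus $|\beta|\le1/(dY)$. For fixed $d$ and $\beta$, the condition that $a/d+\beta$ lie on its arc restricts $\bar a$ to an interval of length at most $d$.

Write $d=d_1d_2$, where every prime factor of $d_1$ divides $DD'$ and $(d_2,DD')=1$. We claim that for any such interval,
$$\sum_{a}\mathcal G(a,d;\xi)\overline{\mathcal G'(a,d;\xi')}\ll N^\varepsilon\,qDD'\,\frac{d_1\,d_2^{1/2}(\Delta,d_2)^{1/2}}{d^2}.\tag{2.5}$$
By the Chinese remainder theorem, each summand is a product of two factors. The factor belonging to $d_1$ depends only on $a$ modulo $d_1$, and it is $O(qDD'/d_1^2)$ by Lemma 2.3(i). By Lemma 2.3(iii) the other factor is
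$$d_2^{-2}\,e\big((h_1a+h_2\bar a+h_3)/d_2\big),\qquad (h_1,d_2)=(\Delta,d_2).$$
Fix $a$ modulo $d_1$. What remains is an incomplete Kloosterman sum modulo $d_2$. By completion and Weil's bound [I-K, Chapters 11, 12] it is $O(d_2^{1/2+\varepsilon}(\Delta,d_2)^{1/2})$. This proves (2.5).

When $\xi=\xi'=0$, Lemma 2.3 shows that the sum vanishes unless $d_1=1$, and that the factor $qDD'$ can be omitted.

Now insert (2.2) in (2.4). Consider first the term $\xi=\xi'=0$. For $d\le P$ we have $|\beta|>Y^{-3/2}$ on $\mathfrak m$, so these arcs are negligible by (2.3). By Lemma 2.4(i), the remaining arcs contribute
$$\ll N^\varepsilon\sum_{d>P}\frac{(\Delta,d)^{1/2}}{d^{3/2}}\int|\hat\psi_m\hat\psi_{m'}|\,d\beta\ll N^{2\varepsilon}XP^{-1/2}.$$

For the other terms, Lemma 2.4 and the bound $\int|\mathcal I(\beta,0)|\,d\beta\ll1$ give
$$\int_{|\beta|\le1/(dY)}\ \sum_{(\xi,\xi')\ne(0,0)}|\mathcal I(\beta,\xi/d)\,\mathcal I'(\beta,\xi'/d)|\,d\beta\ll q\,dY .$$
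There are $O(N^\varepsilon)$ possible values of $d_1\le Y$. So by (2.5) these terms contribute
$$\ll N^{2\varepsilon}(LM)^c\,Y\sum_{d_2\le Y}\frac{(\Delta,d_2)^{1/2}}{d_2^{1/2}}\ll N^{3/4+3\varepsilon}(LM)^c .$$
For $\delta$ small this is $O(N^{4/5})$, while $XP^{-1/2}\ge N^{4/5}$. This proves (2.4). $\square$

### 2.4 The major arcs

**Lemma 2.6.** *If $n=n_b+Wk\in\mathcal P$, then*
$$\int_{\mathfrak M}S(\theta)e(-k\theta)\,d\theta\gg\frac M{\sqrt q\,W\log^4N}.$$

*Proof.* Let $C_d$ denote Ramanujan's sum. We have $k_m^*-k=(N-Bmn)/(BmW)$ and $\psi_m(k)=1$. So by (2.3) and Lemmas 2.3 and 2.4, the integral equals
$$\sum_{\substack{d\le P\\(d,L)=1}}\frac{\chi(d)}d\sum_wC_d\big(N-Bnf(w)\big)+O(1).\tag{2.6}$$
Here $w\in R$ is subject to $M<f(w)\le2M$, $f(w)\equiv b\pmod W$ and $(f(w),dN)=1$.

Let $\varrho_b$ be the proportion of $w$ modulo $W$ with $f(w)\equiv b$. Let $\varrho(t)$ be the proportion of $w$ modulo $t$ with $f(w)\equiv0$. Then $1-\varrho(\varpi)\ge(1-1/\varpi)^2$ for every prime, and for $\varpi\nmid2q$ we have $1-\varrho(\varpi)=\nu(\varpi)(\varpi-1)/\varpi^2$.

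Since $n$ is a value of $f$, the class $b=f(u_1)n^{-1}$ lies in the image of the homomorphism $f:(R/W)^\times\to(\mathbb Z/W)^\times$. The source has order at least $\varphi(W)^2$. Hence
$$\varrho_b\ge\varphi(W)/W^2\gg1/(W\log N).$$

We detect coprimality with $N$ by Möbius inversion over $t\mid N$ with $(t,dL)=1$. The terms $t>M^{1/4}$ contribute $O(N^\varepsilon dM^{3/4})$ to the inner sum in (2.6). For $t\le M^{1/4}$, each class modulo $tdW$ contains
$$\frac{\pi M}{\sqrt q\,(tdW)^2}+O\Big(\frac{\sqrt M}{tdW}\Big)$$
points with $M<f(w)\le2M$. As $n$ is a prime greater than $P$, the number $Bn$ is a unit modulo $d$. Therefore
$$\sum_{\substack{w\bmod d\\(f(w),d)=1}}C_d(N-Bnf(w))=\nu(d)\mu(d)C_d(N).$$
Extending the main term to all $t$, we find that the inner sum in (2.6) is
$$\frac{\pi M\varrho_b}{\sqrt q}\cdot\frac{\nu(d)\mu(d)C_d(N)}{d^2}\prod_{\substack{\varpi\mid N\\ \varpi\nmid dL}}(1-\varrho(\varpi))+O(N^\varepsilon d^2WM^{3/4}).$$
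So (2.6) equals
$$\frac{\pi M\varrho_b}{\sqrt q}\prod_{\substack{\varpi\mid N\\ \varpi\nmid L}}(1-\varrho(\varpi))\sum_{\substack{d\le P\\(d,L)=1}}E(d)+O(N^\varepsilon WMP^{-1/2}),$$
where $E$ is multiplicative, supported on squarefree integers, and
$$E(\varpi)=\frac{\chi(\varpi)\nu(\varpi)}{\varpi^3}\quad(\varpi\nmid N),\qquad E(\varpi)=-\frac{\chi(\varpi)}\varpi\quad(\varpi\mid N).$$
Since $E(d)\ll d^{\varepsilon-2}(d,N)$, the sum can be completed with error $O(N^\varepsilon/P)$. The product and the completed sum together are
$$\gg\prod_{\varpi\mid N}(1-1/\varpi)^3\gg(\log N)^{-3}.$$
The errors are smaller than the main term once $c_1$ is large. $\square$

*Proof of Proposition 2.2.* Sum (2.1) over all $b$ and all $n\in\mathcal P$ with $n\equiv n_b\pmod W$. Each $n\in\mathcal P$ occurs once. By Lemma 2.6 the major arcs contribute
$$\gg\frac{XM}{Wq^c\log^5N}.$$
By the inequalities of Cauchy and Bessel and Lemma 2.5, the minor arcs contribute
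$$\ll WX^{1/2}\max_b\Big(\int_{\mathfrak m}|S|^2\Big)^{1/2}\ll N^\varepsilon L^cXMP^{-1/4}.$$
This is negligible in comparison once $c_1$ is large. Since $XM/W=N/(16AL)$ and $m\le 2M$, the proposition follows. $\square$

### 2.5 Proof of Theorem 2.1

Put $Z=\lceil\sqrt{N/A}/(ML)\rceil$. Repeat the following trial until it succeeds.

1. Choose $m$ uniformly in $(M,2M]$, together with its factorization. Bach's algorithm [Ba] does this in expected polynomial time. Stop the trial unless $m$ is admissible and $m=f(w)$ for some $w$. Find such a $w$.
2. Choose uniformly one of the $\nu(m)$ cosets in $V_m$, with representative $v'\in[0,2mL)^2$.
3. Choose $z\in[-Z,Z]^2\cap\mathbb Z^2$ uniformly and put $v=v'+2mLz$. If $F(v)/m$ is a prime of the form $f(y)$, output $v$ and $u=wy$.

The output satisfies $f(u)=F(v)$, as required.

In step 1 we run Cornacchia's algorithm for each $t^2\mid m$ and each square root of $-q$ modulo $m/t^2$. There are at most $\tau(m)^2$ cases, and the mean of $\tau(m)^2$ is $O(\log^3M)$.

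In step 2, one solution of $Af(v)\equiv N\pmod m$ is found from the factorization by taking square roots and lifting. Multiplying it by $y/\bar y$, with $y$ uniform in $(R/m)^\times$, gives a uniform solution by Hilbert's Theorem 90.

Step 3 needs a primality test and Cornacchia's algorithm. So a trial takes expected polynomial time.

Every $v$ counted by $T(m)$ has $Af(v)<N$, so it can occur in step 3. Hence, given $m$ with $\alpha(m)>0$, the trial succeeds with probability at least
$$\sigma(m)=\frac{T(m)}{\nu(m)(2Z+1)^2}\le1 .$$
By Proposition 2.2, $\sum\alpha(m)\sigma(m)\gg M/(q^c\log^5N)$. Also $\sum\alpha(m)^2\ll M\log^3M$. Cauchy's inequality now gives
$$\frac1M\sum_{\alpha(m)>0}\sigma(m)\gg\frac1{q^c\log^{13}N}.$$
So the expected number of trials is polynomial in $q$ and $\log N$. $\square$

## Section 3. Norm Equations in Quaternion Orders

We return to $q=q(p)$. By Linnik's theorem $q\le p^c$. The algebra $H$ is generated by $i,j$ with $i^2=-q$, $j^2=-p$ and $ij=-ji$ (see [K-L-P-T]). With $R=\mathbb Z[i]$ we have
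$$\operatorname{nrd}(u+vj)=f(u)+pf(v).$$
Fix a maximal order $\mathcal O_0\supset R+Rj$. The index is $4q$, and $\mathcal O_0$ can be computed efficiently [Vo]. Any other model of $H$ with a given maximal order can be identified with this one in polynomial time [H-W, Proposition 1].

### 3.1 Local analysis

Put $\lambda=2$ if $q\le2$ and $\lambda=q$ otherwise. Let $U\subset\mathbb Z_\lambda^\times$ be the group of norms of units of $R\otimes\mathbb Z_\lambda$. It consists of the units $\equiv1\pmod4$ if $q=1$, of those $\equiv1,3\pmod 8$ if $q=2$, and of the squares otherwise. In each case $U$ has index two, contains $1+\lambda^3\mathbb Z_\lambda$, and contains neither $-1$ nor $p$.

**Proposition 3.1.** *Let $A,B$ be coprime positive integers with $(AB,2qN)=1$ and $A/B\notin U$. Suppose that $u_0,v_0\in R$ are given with*
$$Bf(u_0)\equiv N\pmod A,\qquad Af(v_0)\equiv N\pmod B .$$
*If $N\ge(2qAB)^{c_2}$, one can efficiently find $u,v\in R$ with $v\equiv v_0\pmod B$ and $Af(v)+Bf(u)=N$.*

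*Proof.* We choose $s,t\in R$, with norms dividing $4\lambda^5$, and put $A'=Af(s)$, $B'=Bf(t)$. We arrange that $A'f(v)+B'f(u)=N$ has a solution in units of $R\otimes\mathbb Z_\varpi$ for every $\varpi\mid2qAB$.

*The prime $\lambda$.* Write $\lambda=f(\eta)$, where $\eta=1+i$ if $q=1$ and $\eta=i$ otherwise. If $\lambda^3\mid N$, take $s=t=v=1$. Then $(N-A)/B\in U$, so it is a value $f(u)$.

Otherwise $N=\lambda^aN'$ with $a\le2$ and $N'\in AU\cup BU$. If $N'\in AU$, take $s=\eta^a$, $t=\eta^{a+3}$ and $u=1$. Then we need $f(v)=(N'-\lambda^3B)/A$, which lies in $U$. The case $N'\in BU$ is symmetric.

*The prime $2$, when $q\ge3$.* Here $f$ takes every $2$-adic unit value. If $N$ is even, take $v=1$. If $N$ is odd, replace $t$ by $2t$ and take $u=1$. The factor $2$ is a unit at $\lambda$, so solubility there is unaffected.

*The primes dividing $AB$.* At those dividing $B$ take $u=1$ and $v=\rho s^{-1}v_0$. Here $\rho\equiv1\pmod B$ is a square root of $(N-B')/(Af(v_0))$, which Newton's iteration finds without factoring $B$. The primes dividing $A$ are treated in the same way, using $u_0$.

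Put $L=2qA'B'^2\le(2qAB)^c$. The Chinese remainder theorem gives $u_1,v_1$ as in Theorem 2.1 for the coefficients $A',B'$, with $sv_1\equiv v_0\pmod B$. If that theorem returns $(u,v)$, we output $(tu,sv)$. $\square$

The form $f$ represents every unit modulo $p$, and a representation is easily found. Taking $(A,B)=(1,p)$, we obtain:

$$\text{for }N\ge p^{c_3}\text{ prime to }p,\text{ an element of }\mathcal O_0\text{ of norm }N\text{ can be found efficiently.}\tag{3.1}$$

### 3.2 Ideals of prime norm

The first lemma is a version of the strong approximation step in [K-L-P-T]. Using both $R$ and $Rj$ removes the quadratic residue condition which occurs there.

**Lemma 3.2.** *Let $r\neq p$ be a prime with $r\equiv-1\pmod{4q}$. Let $J_1,J_2\subset\mathcal O_0$ be left ideals of norm $r$, and let $N\ge(pr)^{c_3}$ be prime to $pr$. Then one can efficiently find $\gamma\in\mathcal O_0$ with $\operatorname{nrd}\gamma=N$ and $J_1\gamma\subset J_2$.*

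*Proof.* We have $\mathcal O_0/r=(R+Rj)/r\cong M_2(\mathbb F_r)$. The ideal $J_k$ is the annihilator of a line $l_k\subset\mathbb F_r^2$. For $\gamma$ invertible modulo $r$, the inclusion $J_1\gamma\subset J_2$ means that $\gamma l_2=l_1$.

Since $r\equiv-1\pmod{4q}$, the ring $R/r$ is a field. Its nonzero elements act transitively on the lines. So there are nonzero $y_1,y_2\in R/r$ with
$$y_1l_2=l_1,\qquad y_2j\,l_2=l_1,$$
and they are found by linear algebra.

The element $y_1^{-1}y_2j$ has trace zero and preserves $l_2$. Its eigenvalues are therefore $\pm t$ with $t\in\mathbb F_r^\times$. Its norm $pf(y_2)/f(y_1)=-t^2$ is a nonresidue, because $r\equiv3\pmod4$. Hence one of $f(y_1)$ and $pf(y_2)$ is $N$ times a square modulo $r$.

In the first case choose $v_0$, congruent modulo $r$ to a scalar multiple of $y_1$, with $f(v_0)\equiv N\pmod{pr^2}$. Apply Proposition 3.1 with $(A,B)=(1,pr^2)$ and put $\gamma=v+ruj$.

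In the second case choose $v_0$, congruent modulo $r$ to a scalar multiple of $y_2$, with $pf(v_0)\equiv N\pmod{r^2}$. Choose $u_0$ with $r^2f(u_0)\equiv N\pmod p$. Apply Proposition 3.1 with $(A,B)=(p,r^2)$ and put $\gamma=ru+vj$. $\square$

**Lemma 3.3.** *Let $I$ be a left $\mathcal O_0$-ideal, and let $X\ge p^{c_4}$ and $\log N\le\sqrt X$. One can efficiently find $x\in I$ such that $r=Q_I(x)$ is a prime with*
$$\sqrt X<r\le X,\qquad r\equiv-1\pmod{4q},\qquad r\nmid N .$$

*Proof.* Let $I_1=\mathcal O_0,\dots,I_h$ represent the left ideal classes, and let $w_a\le24$ be the number of units in the right order of $I_a$. Then $\sum1/w_a=(p-1)/24$. Let $\Theta_{ab}$ be the number of representations of a prime $r\ne p$ by the normalized norm form of $I_b^{-1}I_a$.

The symmetric matrix $(\Theta_{ab}/\sqrt{w_aw_b})$ is conjugate to the Brandt matrix [Vo, Chapter 41]. It has the eigenvector $(w_a^{-1/2})$ with eigenvalue $r+1$. Its other eigenvalues are Hecke eigenvalues of cusp forms of weight two, so they are at most $2\sqrt r$ in absolute value. Hence
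$$\Big|\Theta_{ab}-\frac{24(r+1)}{p-1}\Big|\le48\sqrt r .$$
In particular $Q_I$ represents every prime $r\ge16p^2$ at least $12r/p$ times.

By (P) there are $k\gg X/(q^c\log X)$ primes of the required kind. Their sum is at least $k^2/2$, so at least $6k^2/p$ vectors $x$ are suitable.

The Gram determinant of $Q_I$ is $p^2/16$. In an LLL-reduced basis, the ellipsoid $Q_I\le X$ is therefore contained in a box with $O(X^2/p)$ lattice points. A uniform point of this box is suitable with probability $\gg(k/X)^2$. $\square$

### 3.3 Completion of the proofs of Theorem 1.1 and Corollary 1.2

*Proof of Theorem 1.1.* Let $\mathcal O$ be the left order of $I$. Put $I_1=\mathcal O_0\mathcal O$ and $I_2=I_1I$. These are fractional left $\mathcal O_0$-ideals, and $I=I_1^{-1}I_2$. We replace them by integral ideals of one and the same prime norm.

Put $X_1=N^{1/(2c_3)}$ and $X_2=X_1^{1/(4c_3)}$. If $\kappa$ is large, Lemma 3.3 gives integral ideals
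$$J_1=I_1x_1,\qquad J=I_2x'$$
of prime norms $r_1\in(\sqrt{X_1},X_1]$ and $r_2\in(\sqrt{X_2},X_2]$. Both primes are $\equiv-1\pmod{4q}$ and prime to $pN$. Moreover
$$r_2\ge p^{c_3},\qquad r_1\ge(pr_2)^{c_3},\qquad N\ge(pr_1)^{c_3}.$$

By (3.1) we find $\gamma_0\in\mathcal O_0$ of norm $r_2$. By Lemma 3.2 we find $\gamma_1$ of norm $r_1$ with $\mathcal O_0\gamma_0\gamma_1\subset J$. Then $Q_J(\gamma_0\gamma_1)=r_1$, which gives an integral ideal $J_2=I_2x_2$ of norm $r_1$.

Apply Lemma 3.2 once more to find $\gamma$ of norm $N$ with $J_1\gamma\subset J_2$. Then
$$\gamma\in J_1^{-1}J_2=x_1^{-1}Ix_2 .$$
Since $J_1$ and $J_2$ have equal norms, $\operatorname{nrd}(x_1)/\operatorname{nrd}(x_2)=\operatorname{nrd}(I)$. So $x=x_1\gamma x_2^{-1}$ lies in $I$ and has $Q_I(x)=N$. $\square$

*Proof of Corollary 1.2.* We use the following unconditional result of Page and Robert, in the form [H-W, Proposition 4]. Given $\operatorname{End}(E)\cong\mathcal O$ and a left ideal $J\subset\mathcal O$, an efficient representation of the isogeny $E\to E/E[J]$ can be computed in polynomial time.

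Let $\operatorname{End}(E')\cong\mathcal O'$, with both orders inside $H$. Let $\mathfrak P$ be the two-sided ideal of $\mathcal O$ of norm $p$. By Deuring's correspondence, the classes of $\mathcal O\mathcal O'$ and $\mathfrak P\mathcal O\mathcal O'$ correspond to $E'$ and its Frobenius conjugate, in some order. Theorem 1.1 gives an integral ideal of norm $N$ in each class. We compute both isogenies and keep one whose target is $E'$. This proves (i).

For (ii), take $N$ to be the least power of $\ell$ with $N\ge p^\kappa$. Divide the resulting ideal by a power of $\ell$ to get an integral ideal $J\not\subset\ell\mathcal O$, say of norm $\ell^e$. For $0\le s\le e$ the ideal $J+\ell^s\mathcal O$ has norm $\ell^s$. The corresponding curves can be computed, and they form a path from $E$ to $E'$. Each edge is found by applying Vélu's formulas to the $\ell+1$ possible kernels. $\square$

## Section 4. Hermitian Lattices

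We consider right $\mathcal O_0$-lattices $\Lambda$ with a positive definite hermitian form $h$, and write $h(x)=h(x,x)$. The dual lattice is
$$\Lambda^\sharp=\{y:h(\Lambda,y)\subset\mathcal O_0\}.$$
A self-dual lattice has an orthonormal basis locally at every prime [Sh]. So if it has rank $g$, the bilinear form $\operatorname{trd}h$ has determinant $p^{2g}$ on it.

**Lemma 4.1.** *In a self-dual lattice $\Lambda$ of rank $g$, one can efficiently find $x$ with $h(x)=\ell^{2e}\le(\ell p)^{cg^2}$.*

*Proof.* If $g=1$, then $(\Lambda,h)$ is an ideal with its normalized norm form, and Theorem 1.1 applies. Suppose that $g\ge2$.

We use twice the fact that a nonzero quadratic form over $\mathbb F_\varpi$ is nonzero on a proportion at least $(1-1/\varpi)^2$ of the vectors.

Choose $x_1$ with uniform coordinates modulo $2qp\ell$ in an LLL-reduced basis of $\Lambda$. With probability $\gg1$, the integer $A=h(x_1)$ is prime to $2qp\ell$. Also $A\le(\ell p)^{cg^2}$.

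Let $\Lambda_1\subset\Lambda$ be the orthogonal complement of $x_1$ and $x_1i$ for $\operatorname{trd}h$. Its determinant is at most $4qA^2p^{2g}$. For $x_2\in\Lambda_1$ we have $h(x_1,x_2)\in\mathbb QRj$. Hence, with $B=h(x_2)$,
$$h(x_1v+x_2u)=Af(v)+Bf(u)\qquad(u,v\in R).$$
Choose $x_2$ with uniform coordinates modulo $8q\ell A$ in an LLL-reduced basis of $\Lambda_1$. Then $B\le(\ell p)^{cg^2}$. We need $(B,2q\ell A)=1$ and $A/B\notin U$.

At a prime $\varpi\mid2q$ the number $A$ is a unit. So $\Lambda_1\otimes\mathbb Z_\varpi$ has $\mathcal O_0\otimes\mathbb Z_\varpi$ as an orthogonal summand. The norm maps this summand onto $\mathbb Z_\varpi$. Thus $B$ lies in any prescribed class modulo $8q$ with probability at least $(8q)^{-4}$.

At the other primes $\varpi\mid\ell A$, the form $h$ is nondegenerate modulo $\varpi$ in $4g\ge8$ variables. So it does not vanish identically on $\Lambda_1/\varpi\Lambda_1$, which has codimension two. Therefore polynomially many trials give a suitable $x_2$.

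Take the least $N=\ell^{2e}\ge(2qAB)^{c_2}$. By [A-E-M], a congruence $x^2+qy^2\equiv k\pmod n$ with $n$ odd and $(qk,n)=1$ can be solved in expected polynomial time, without factoring $n$. This supplies the $u_0,v_0$ of Proposition 3.1, which then gives $x=x_1v+x_2u$. $\square$

*Proof of Theorem 1.4.* Let $\Lambda$ be self-dual of rank $g$, and let $x$ be as in Lemma 4.1. The lattice $\Lambda'=\Lambda\cap x^\perp$ is integral, and its dual is the projection of $\Lambda$ to $x^\perp$. Hence $\ell^{2e}\Lambda'^\sharp\subset\Lambda'$.

We enlarge $\Lambda'$ to a self-dual lattice. Fix $\epsilon\in\mathcal O_0$ which reduces to an idempotent of rank one in $\mathcal O_0/\ell\cong M_2(\mathbb F_\ell)$. If $\Lambda'\ne\Lambda'^\sharp$, choose $z\in\Lambda'^\sharp\setminus\Lambda'$ with $\ell z\in\Lambda'$. After replacing $\epsilon$ by $1-\epsilon$ if necessary, $z\epsilon\notin\Lambda'$. Since $h(z)\in\ell^{-1}\mathbb Z$ and $\ell\mid\operatorname{nrd}\epsilon$, we have $h(z\epsilon)\in\mathbb Z$. So $\Lambda'+z\epsilon\mathcal O_0$ is a strictly larger integral lattice.

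After $O(ge)$ such steps we reach a self-dual lattice $\Lambda''\subset x^\perp$ of rank $g-1$, with $\ell^{2e}\Lambda''\subset\Lambda$. We repeat the construction in $\Lambda''$. Rescaling the vectors found by powers of $\ell$, we obtain $g$ orthogonal vectors of $\Lambda$ of the same norm $\ell^{2s}\le(\ell p)^{cg^3}$. All the lattices that occur have polynomial size.

Apply this to $\mathcal O_0^g$ with the forms $G_1$ and $G_2$. After a further rescaling we have $\Phi_1,\Phi_2\in M_g(\mathcal O_0)$ with $\Phi_k^*G_k\Phi_k=\ell^{2s}1_g$. Then $\Phi_1\Phi_1^*G_1=\ell^{2s}1_g$, and so $\Phi=\Phi_2\Phi_1^*G_1$ satisfies $\Phi^*G_2\Phi=\ell^{4s}G_1$. $\square$

## Section 5. Paths in Ramanujan Graphs

We recall the construction in [L-P-S]. The generators of $X^{\ell,r}$ are the images in $PGL_2(\mathbb F_r)$ of the $\ell+1$ integral Hamilton quaternions of norm $\ell$ which are $\equiv1\pmod2$ and have positive real part. The reduction map is
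$$i\mapsto\begin{pmatrix}\sqrt{-1}&0\\0&-\sqrt{-1}\end{pmatrix},\qquad j\mapsto\begin{pmatrix}0&1\\-1&0\end{pmatrix}.$$
Every integral quaternion $\equiv1\pmod2$ of norm $\ell^e$ is, up to a scalar, a word of length at most $e$ in the generators. This word is found by trial division. All eigenvalues of the graph other than $\pm(\ell+1)$ have absolute value at most $2\sqrt\ell$.

Let $T,T'\subset PSL_2(\mathbb F_r)$ be the images of the elements $a+bi$ and $a+bj$, respectively, with $a^2+b^2=1$.

**Lemma 5.1.** *Every element of $T\cup T'$ can be written as a word of length $O(\log_\ell r)$ in expected time polynomial in $\ell$ and $\log r$.*

*Proof.* The automorphism exchanging $i$ and $j$ reduces the case of $T'$ to that of $T$. Let the given element be the image of $v_0\in\mathbb Z[i]$ with $f(v_0)\equiv1\pmod r$, where $q=1$.

Put $A=1$, $B=4r^2$, $L=2B^2$ and $u_1=1$. Take the least $N=\ell^{2e}\ge L^{c_1}$. Since $N-B\equiv1\pmod4$, Hensel's lemma gives $v_1$ with
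$$v_1\equiv1\pmod2,\qquad v_1\equiv\ell^ev_0\pmod r,\qquad f(v_1)\equiv N-B\pmod{4L}.$$
Theorem 2.1 yields $u,v$. The quaternion $v+2ruj$ has norm $N$, is $\equiv1\pmod2$, and has the required image. $\square$

*Proof of Theorem 1.5.* We follow [P-L-Q] and [Sa] in reducing to tori. It suffices to write a given vertex $\gamma$ as a short word. After multiplying by one generator we may assume that $\gamma\in PSL_2(\mathbb F_r)$. The hypotheses imply $r\ge13$.

For $a^2+b^2=1$ and $abtt'\neq0$,
$$\begin{pmatrix}t&0\\0&t^{-1}\end{pmatrix}\begin{pmatrix}a&b\\-b&a\end{pmatrix}\begin{pmatrix}t'&0\\0&t'^{-1}\end{pmatrix}=\begin{pmatrix}tt'a&tb/t'\\-t'b/t&a/(tt')\end{pmatrix}.$$
The right side determines $a$ and $b$ up to sign. Given these, it determines $(t,t')$ up to a common sign. There are $(r-1)^2(r-5)$ choices of the parameters. So such products make up a proportion $\gg1$ of $PSL_2(\mathbb F_r)$. Taking square roots, we can recognize them and recover their factors.

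Since $2\sqrt\ell/(\ell+1)\le\ell^{-1/6}$, a random word $w$ of a suitable even length $O(\log_\ell r)$ takes each value in $PSL_2(\mathbb F_r)$ with at least half the uniform probability. After $O(1)$ trials on average, $\gamma w^{-1}$ is a product of the above form. We apply Lemma 5.1 to its three factors and append $w$. $\square$
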